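\documentclass[11pt,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}

\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\I}{{\rm I}}
\renewcommand{\H}{{\rm H}}
\newcommand{\Rmix}{R_{\rm mix}}
\newcommand{\cE}{\mathcal{E}}

\begin{document}

\title{Superposition of Short Codebooks Beats the Cover--El~Gamal Lower Bound and Gives the First-Order Capacity of the Symmetric Primitive Relay Channel}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The symmetric primitive relay channel is studied, in which the relay and the destination observe the source through independent copies of one channel and the relay reaches the destination through a link of rate $R_0$. A two-level superposition scheme is presented. The first level selects short codebooks, and the relay forwards only those second level words that its noise happens to let it decode. For the Gaussian channel and every discrete channel of positive dispersion, it is shown that $C(R_0)=C(0)+R_0-\Theta(R_0^2)$ as $R_0\to0$. It follows that the mixed decode-and-compress lower bound of Cover and El~Gamal is not the capacity of the relay channel. It fails for every noisy binary symmetric channel of positive capacity, as does each of its finite-letter extensions. In the Gaussian case the gap to $C(0)+R_0$ is determined within a universal factor for all signal to noise ratios and all $R_0$, and the exact condition under which the relay lowers the minimum energy-per-bit is found.
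\end{abstract}

\section{Introduction}

The three-node relay channel is the smallest network in which one terminal helps another, and its capacity is unknown. The benchmark lower bound has long been the mixed strategy of Cover and El~Gamal \cite[Theorem 7]{CE79}. There the relay decodes one part of the message, as in decode-and-forward (DF), and quantizes its observation of the rest, as in compress-and-forward (CF). To our knowledge, it has remained open whether this strategy or one of its refinements always achieves capacity.

The classical test case is the symmetric primitive relay channel singled out by Cover \cite{Cov87}. The relay and the destination see the source through independent copies of the same channel, and a noiseless link of rate $R_0$ joins them. Write $C(R_0)$ for the capacity. The behavior of $C(R_0)$ near saturation is now understood \cite{WBO19,Liu22}. Near $R_0=0$ the known bounds disagree already in their first derivative. The upper bounds allow each of the first relay bits to be worth a full bit, while the known schemes extract only a fraction of a bit.

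The difficulty for the known schemes is simple to state. DF gains nothing, since any long codeword that the relay can decode is also decoded by the destination. CF does gain, but a fixed fraction of the link is spent on describing the noise at the relay.

Parvaresh and Etkin \cite{PE12} met a similar obstacle in parallel relay networks at low signal to noise ratio (SNR). There the relays avoid forwarding noise if the source transmits in bursts, but bursts waste rate. Their remedy is to let one part of the message choose the burst pattern. The relays decode only that part, and the decoded pattern tells them where to forward and where to stay silent. Thus a structure that is imposed for the sake of the relay carries information of its own.

In this work we apply that idea with a different structure. The first level codeword chooses, for each block of $k$ symbols, a \emph{short codebook} whose rate equals the capacity of the direct link. The second level picks one word from it. At this rate a short word is decodable about half of the time, and the relay and the destination succeed on different blocks. The relay forwards the words that it decodes and is silent on the others. It then delivers order $\sqrt k$ useful nats per block, and the only noise it describes is one bit per block. Short codebooks waste order $\sqrt k$ nats per block on the direct link, which would cancel the gain, but the first level recovers this loss exactly. We call the scheme superposition selective decode-and-forward (SSDF).

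We obtain the following results.
\begin{itemize}
\item For every discrete channel of positive dispersion, $C(R_0)=C(0)+R_0-\Theta(R_0^2)$. The cut-set bound therefore gives the exact slope at $R_0=0$, and the strengthened upper bounds have the right second-order exponent.
\item For every discrete channel with positive transition probabilities and positive capacity, the mixed strategy is strictly below capacity when $R_0$ is small. Its share of the true relaying gain can be arbitrarily small.
\item For the Gaussian channel, $C(0)+R_0-C(R_0)$ and the energy saved by relaying are each determined within a universal factor.
\end{itemize}
We do not determine the coefficient of $R_0^2$, nor $C(R_0)$ at a fixed $R_0>0$.

Section~\ref{sec:model} defines the channel. Section~\ref{sec:ach} treats the existing schemes and SSDF, and Section~\ref{sec:upper} collects the upper bounds. Section~\ref{sec:analysis} compares the bounds, Section~\ref{sec:energy} turns to energy-per-bit, and Section~\ref{sec:conclusion} concludes. Proofs are deferred to the appendices.

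\subsection{Related work}

The mixed strategy was refined through backward decoding in \cite{CMG07}, and CF was generalized to noisy network coding in \cite{LKEC11}. Schemes for primitive relay channels are surveyed in \cite{Kim07}. Bounds on the minimum energy-per-bit of Gaussian relay channels were derived in \cite{EMZ06}.

Zhang \cite{Zha88} first showed that the cut-set bound is loose for the primitive relay channel. Quantitative improvements were obtained by geometric methods \cite{WOX17,WBO19}, by reverse hypercontractivity \cite{LO20}, and by an auxiliary receiver \cite{EGN22}. The converse halves of our theorems are those of \cite{LO20} and \cite{EGN22}. Our contribution is the achievability that matches them. Recent work includes a new upper bound for the primitive diamond channel \cite{GLL26} and a counterexample to a proposed capacity formula for the relay channel \cite{Shi26}.

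Other classical single-letter inner bounds are now known to be loose, namely that of Han and Kobayashi \cite{NXY15} and that of Marton \cite{HLL26}. Shirani and Pradhan \cite{SP14} showed that short inner codes can beat a single-letter bound in distributed source coding.

Besides the superposition idea of \cite{PE12}, we use three known ingredients. Forwarding only after successful decoding is the selection relaying of \cite{LTW04}, which was designed for fading, whereas here the selection is driven by the noise alone. The relay conveys its output by hashing, as in \cite{CK07}. The fluctuations of short codes are analyzed by the threshold and dispersion arguments found in \cite{PPV10}.

\subsection{Notation}

Boldface letters denote blocks of $k$ symbols. Entropy $\H$ and mutual information $\I$ are measured in nats, as are all rates. The binary entropy function is $h_2$. We write $x^+=\max(x,0)$ and $x^-=\max(-x,0)$, and $1\{\cdot\}$ is the indicator of an event.

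\section{Communication model}
\label{sec:model}

The source sends $X^n$. The destination receives $Y^n$ and the relay receives $Y_r^n$ through the memoryless law
\[
p(y,y_r|x)=w(y|x)\,w(y_r|x).
\]
The relay sends the destination a function of $Y_r^n$ with at most $e^{nR_0}$ values. The capacity $C(R_0)$ is the supremum of the rates at which a uniform message can be decoded with vanishing error probability. The capacity of $w$ is $C=C(0)$. Our main object is the gap
\[
\Gamma(R_0)=C+R_0-C(R_0).
\]

We consider two kinds of channels $w$. In the \emph{discrete} case the alphabets are finite. In the \emph{Gaussian} case $Y=X+Z$ and $Y_r=X+Z_r$, with independent $\mathcal N(0,1)$ noises, and the average input power is at most $P$.

Fix a capacity-achieving input distribution $p$, with output distribution $q$, and let $i(x;y)=\ln(w(y|x)/q(y))$. For blocks, $i(\bx;\by)$ is the sum of this quantity over the $k$ symbols. With $X\sim p$, define
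\[
V={\rm Var}\,[\,i(X;Y)\,],\qquad \kappa={\rm Cov}\,[\,i(X;Y),\,i(X;Y_r)\,]/V .
\]
We call $V$ the dispersion and assume $V>0$. In the discrete case $\E[i(X;Y)|X]=C$ almost surely, so $\kappa=0$. In the Gaussian case
\begin{equation}
\label{eq:Vk}
V=\frac{P}{1+P},\qquad \kappa=\frac{P}{2(1+P)},
\end{equation}
as verified in Appendix~\ref{app:lemma}.

To compare with bounds stated for general relay channels, we replace the noiseless link by any discrete memoryless channel $X_r\to T$ of capacity $R_0$, independent of everything else. This gives an ordinary discrete memoryless relay channel with destination output $Y_D=(Y,T)$. Its capacity is at least $C(R_0)$, because the relay can send its index with a channel code one block later.

\section{Achievable rates}
\label{sec:ach}

\subsection{Existing communication schemes}

For a discrete memoryless relay channel define
\begin{equation}
\label{eq:mix}
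\begin{split}
\Rmix=\sup\min\big\{\,&\I(U;Y_r|X_r)+\I(X;\hat Y,Y_D|X_r,U),\\
&\I(X,X_r;Y_D)-\I(Y_r;\hat Y|U,X,X_r,Y_D)\,\big\},
\end{split}
\end{equation}
where the supremum is over all $p(u,x,x_r)\,p(\hat y|u,x_r,y_r)$.

Taking $\hat Y$ constant gives partial DF. Taking $U$ constant, with independent inputs, gives CF and noisy network coding. The bound of \cite[Theorem 7]{CE79} has the same two terms, but it conditions $\I(U;Y_r|X_r)$ on a second auxiliary variable, restricts the joint distribution, and imposes a side constraint, which \cite{CMG07} relaxes. Merging the second auxiliary variable into $U$ can only increase that term, and it leaves the other terms unchanged. A timesharing variable can likewise be merged into $U$. Since \eqref{eq:mix} has no side constraint, $\Rmix$ is at least as large as all of these rates.

Let $\Rmix^{(\ell)}$ be $1/\ell$ times the value of \eqref{eq:mix} for the channel whose letters are $\ell$ consecutive uses of the original one.

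\begin{prop}
\label{prop:mix}
Let $w$ be discrete with positive entries, and put $\varepsilon=\min_{x,x',y}w(y|x)/w(y|x')$. For every $\ell\ge1$ and every link of capacity $R_0$,
\[
\Rmix^{(\ell)}\le C+(1-\varepsilon^\ell)R_0 .
\]
\end{prop}
\begin{proof}
See Appendix~\ref{app:mix}.
\end{proof}

In the Gaussian case, CF with Gaussian codebooks has slope $P/(1+2P)$ at $R_0=0$. It gains less than $R_0/2$ at every power, and hence also when it is used in bursts.

\subsection{The superposition selective decode-and-forward scheme}

We begin with a standard coding statement. It is the mixed strategy applied to blocks of $k$ symbols.

\begin{prop}
\label{prop:code}
Let $(U,\bX)$ be any random pair, with $\E\|\bX\|^2\le kP$ in the Gaussian case. Let $W=f(U,\bY_r)$ take finitely many values. If $kR_0>\H(W|U,\bY)$, then
\begin{equation}
\label{eq:code}
kC(R_0)\ge \min\{\I(U;\bY),\I(U;\bY_r)\}+\I(\bX;\bY,W|U).
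\end{equation}
\end{prop}
\begin{proof}
See Appendix~\ref{app:code}.
\end{proof}

Put
\[
a=\H(W|U,\bX),\qquad b=\H(W|U,\bY).
\]
Here $b$ is the link rate used per block, and $a$ is the part of it that describes noise. By symmetry $\I(U;\bY_r)=\I(U;\bY)$. Also, $W$ and $\bY$ are independent given $(U,\bX)$. The right side of \eqref{eq:code} therefore equals
\begin{equation}
\label{eq:ba}
\I(\bX;\bY)+b-a .
\end{equation}
The first term depends only on the marginal law of $\bX$. The conditional law of $\bX$ given $U$ can thus be designed entirely for the benefit of the relay, provided that it averages to $p^k$.

SSDF makes the following choice. Let $M=\lceil e^{kC}\rceil$ and $\tau\ge\ln2$.
\begin{itemize}
\item The first level symbol is a whole codebook, $U=(\bX_1,\ldots,\bX_M)$, with independent words drawn from $p^k$.
\item The second level symbol is an independent uniform index $J\in\{1,\ldots,M\}$, and the source sends $\bX=\bX_J$.
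\item The relay sets $W$ to the least $j$ with $i(\bX_j;\bY_r)>\ln M+\tau$. If there is no such $j$, it sets $W=0$.
\end{itemize}

\begin{thm}
\label{thm:ssdf}
Let $L=i(\bX;\bY)$, $L_r=i(\bX;\bY_r)$ and $\varphi=h_2(e^{-\tau})+e^{-\tau}\ln M$. For SSDF,
\begin{align}
a&\le \ln2+\varphi, \label{eq:a}\\
b&\ge \E\big[1\{L_r>\ln M+\tau\}\,(\ln M-L)^+\big]-e^{-1}-\varphi, \label{eq:b}
\end{align}
and $C(R_0)\ge C+(b-a)/k$ for every $R_0>b/k$.
\end{thm}
\begin{proof}
See Appendix~\ref{app:ssdf}.
\end{proof}

The expectation in \eqref{eq:b} measures how far the destination is from decoding, on the blocks where the relay succeeds.

\subsection{Timesharing with direct transmission}

By timesharing, $C(R_0)$ is concave in $R_0$. Interpolating between $R_0=0$ and a link rate that decreases to $b/k$ gives
\begin{equation}
\label{eq:ts}
\Gamma(R_0)\le \frac ab\,R_0\qquad\text{for }0<R_0\le b/k .
\end{equation}
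We therefore need only an upper bound on $a$ and a lower bound on $b$.

\section{Upper bounds}
\label{sec:upper}

The cut-set bound gives $\Gamma(R_0)\ge0$. The following sharpening is a simplified form of the bound of Liu and \"Ozg\"ur \cite{LO20}.

\begin{prop}
\label{prop:LO}
Let $w$ be discrete and $\alpha=\sum_y\max_x w(y|x)$. For $0<R_0<2(\alpha-1)$,
\[
\Gamma(R_0)\ge\frac{R_0^2}{4(\alpha-1)} .
\]
\end{prop}
\begin{proof}
Their short argument is recalled in Appendix~\ref{app:LO}.
\end{proof}

Note that $V>0$ implies $C>0$, and hence $\alpha>1$.

For the Gaussian channel we use the bound of El~Gamal, Gohari and Nair for orthogonal receiver components, specialized to equal SNRs at the relay and the destination.

\begin{prop}[\cite{EGN22}]
\label{prop:EGN}
In the Gaussian case, with $S=e^{2R_0}-1$,
\[
C(R_0)\le\frac12\ln\left(1+P+\frac{P(1+P)S}{(1+P)(1+S)-1}\right)
=C+\frac12\ln\left(1+\frac{SV}{S+V}\right).
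\]
\end{prop}

\section{Analysis of SSDF for a weak relay link}
\label{sec:analysis}

The information densities $L$ and $L_r$ fluctuate on the scale $\sigma=\sqrt{kV}$. Theorem~\ref{thm:ssdf} then gives $b$ of order $\sigma$, while $a$ stays bounded. The next lemma makes this precise and chooses $k$.

\begin{lem}
\label{lem:main}
Consider a sequence of instances with $R_0/V\to0$. The channel is either a fixed discrete channel, or Gaussian with a power $P\in(0,1]$ that may vary along the sequence. Then SSDF and \eqref{eq:ts} give
\[
\Gamma(R_0)\le\big(8\pi\ln2+o(1)\big)\frac{R_0^2}{(1-\kappa)^2V}.
\]
\end{lem}
\begin{proof}
See Appendix~\ref{app:lemma}.
\end{proof}

The first level is essential here. For a discrete channel the proof guarantees $b\ge(1-o(1))\sigma/\sqrt{8\pi}$. If the short codebooks were fixed in advance, the rate $\I(U;\bY)$ would be lost. By \eqref{eq:Lambda} in Appendix~\ref{app:ssdf}, this rate is at least $\E(L-\ln M)^+-e^{-1}=(1-o(1))\sigma/\sqrt{2\pi}$, which is twice the guaranteed gain.

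\subsection{Discrete channels}

\begin{thm}
\label{thm:dmc}
For every discrete channel with $V>0$,
\[
\frac1{4(\alpha-1)}\le\liminf_{R_0\to0}\frac{\Gamma(R_0)}{R_0^2}
\le\limsup_{R_0\to0}\frac{\Gamma(R_0)}{R_0^2}\le\frac{8\pi\ln2}{V}.
\]
In particular, $\lim_{R_0\to0}(C(R_0)-C)/R_0=1$.
\end{thm}
\begin{proof}
Combine Proposition~\ref{prop:LO} with Lemma~\ref{lem:main}, in which $\kappa=0$.
\end{proof}

For the binary symmetric channel with crossover probability $\delta\in(0,1/2)$, we have $\alpha-1=1-2\delta$ and $V=\delta(1-\delta)\ln^2\frac{1-\delta}{\delta}$.

\subsection{Suboptimality of the mixed strategy}

\begin{thm}
\label{thm:subopt}
Let $w$ be discrete with positive entries and $C>0$. For every $\ell\ge1$ there is $r_\ell>0$ such that
\[
\Rmix^{(\ell)}<C(R_0)
\]
for every link of capacity $R_0\in(0,r_\ell)$. Moreover,
\[
\limsup_{R_0\to0}\frac{\Rmix-C}{C(R_0)-C}\le1-\varepsilon .
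\]
\end{thm}
\begin{proof}
Suppose that $V=0$. Then $w(y|x)=e^Cq(y)$ for every $y$ and every $x$ in the support of $p$. Summing over $y$ gives $C=0$, a contradiction. So $V>0$, and both claims follow from Theorem~\ref{thm:dmc} and Proposition~\ref{prop:mix}.
\end{proof}

Thus the bound of Cover and El~Gamal is not the capacity of the relay channel, and no extension to a fixed number of letters repairs it. For the binary symmetric channel $1-\varepsilon=(1-2\delta)/(1-\delta)$. At $\delta=0.45$ the mixed strategy gains at most $2/11$ of a bit per relay bit, whereas the true initial gain is one bit. As $\delta\to1/2$ its share of the gain tends to zero.

The conclusion does not depend on exact symmetry. Fix a link and an SSDF code design for which the inequality is strict, and perturb the channel to the relay. Proposition~\ref{prop:code} does not use symmetry, and its entropies are continuous in the channel. The rate $\Rmix$ is continuous as well. Indeed, each term of \eqref{eq:mix} is a combination of conditional entropies of $X$, $Y_r$ or $Y_D$, whose moduli of continuity do not depend on the alphabets of $U$ and $\hat Y$. Hence the strict inequality persists under small perturbations.

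\subsection{The Gaussian channel}

Lemma~\ref{lem:main} is uniform in the SNR. This yields a characterization that holds for all parameters.

\begin{thm}
\label{thm:gauss}
There is a universal constant $K\ge1$ such that, for all $P>0$ and $R_0>0$,
\begin{equation}
\label{eq:gauss}
0.3\,\frac{R_0^2}{V+R_0}\le\Gamma(R_0)\le K\,\frac{R_0^2}{V+R_0},
\qquad V=\frac P{1+P}.
\end{equation}
As $R_0/V\to0$, uniformly in $P$,
\[
(2-o(1))\,\frac{R_0^2}{V}\le\Gamma(R_0)\le 62\,\frac{R_0^2}{V}.
\]
\end{thm}
\begin{proof}
See Appendix~\ref{app:gauss}.
\end{proof}

By comparison, CF with Gaussian codebooks leaves a gap of more than $R_0/2$.

\section{Bounds on the Minimum Energy-Per-Bit}
\label{sec:energy}

Suppose now that the link is a separate Gaussian channel with unit noise variance, power gain $h$ and relay power $P_r$. Then $R_0=\frac12\ln(1+hP_r)$. This is the frequency-division relay channel of \cite{EMZ06}, with the relay and the destination equally far from the source. Writing $C_P$ to show the source power, the minimum energy-per-bit is
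\[
\cE_b=\inf_{P>0,\;P_r\ge0}\ \frac{(P+P_r)\ln2}{C_P\big(\tfrac12\ln(1+hP_r)\big)} .
\]
Direct transmission achieves $2\ln2$. Since CF with Gaussian codebooks gains less than $R_0/2$, it can improve on this only if $h>2$. The true threshold is $h=1$.

\begin{thm}
\label{thm:energy}
If $h\le1$, then $\cE_b=2\ln2$. If $h>1$, then
\[
\frac1{4K}\Big(1-\frac1h\Big)^2\le1-\frac{\cE_b}{2\ln2}\le\Big(1-\frac1h\Big)^2,
\]
where $K$ is the constant of Theorem~\ref{thm:gauss}.
\end{thm}
\begin{proof}
See Appendix~\ref{app:energy}.
\end{proof}

\section{Conclusion}
\label{sec:conclusion}

We let the first level of a superposition code select short codebooks, in place of the burst patterns of \cite{PE12}. A relay that is no stronger than the destination can then decode words that the destination cannot, at no cost to the direct link.

The resulting rates meet the cut-set bound to first order in the link rate, and they meet the strengthened upper bounds in the order of the second term. They exceed the mixed strategy of Cover and El~Gamal, already on the binary symmetric channel. For the Gaussian channel they determine the gap $\Gamma$ and the energy saved by relaying within universal factors.

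The exact coefficient of $R_0^2$ remains open. So does the slope of the capacity when the relay is strictly weaker than the destination, since the first level can then no longer be decoded by the relay for free.

\appendices

\section{Proof of Proposition~\ref{prop:mix}}
\label{app:mix}

It suffices to treat $\ell=1$. The $\ell$-letter channel has the same form, with $C$, $R_0$ and $\varepsilon$ replaced by $\ell C$, $\ell R_0$ and $\varepsilon^\ell$.

Fix a distribution in \eqref{eq:mix} and put $U'=(U,X_r)$. Given $X_r$, the link output $T$ is independent of all other variables, so it can be dropped from every term that is conditioned on $X_r$. Define
\[
A=\I(Y_r;\hat Y|U',X,Y),\qquad G=\I(X;\hat Y|U',Y).
\]
By symmetry $\I(U;Y_r|X_r)=\I(U;Y|X_r)$. The first term in \eqref{eq:mix} therefore equals $\I(U,X;Y|X_r)+G$, which is at most $C+G$. The second term is at most
\[
\I(X;Y)+\I(X_r;T)-A\le C+R_0-A .
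\]
Since $\hat Y$ depends on $(X,Y)$ only through $(U',Y_r)$, we have
\[
A+G=\I(Y_r;\hat Y|U',Y).
\]

Now condition on a value of $(U',Y)$, and let $\pi$ be the conditional law of $X$. Under this conditioning $\hat Y-Y_r-X$ is a Markov chain, and
\[
\Pr(X=x\,|\,Y_r=y)=\frac{\pi(x)w(y|x)}{\sum_{x'}\pi(x')w(y|x')}\ge\varepsilon\,\pi(x).
\]
So $X$ can be generated by passing $Y_r$ through an erasure channel of erasure probability $\varepsilon$, followed by another channel. By data processing, $\I(\hat Y;X)\le(1-\varepsilon)\I(\hat Y;Y_r)$. Averaging over $(U',Y)$ gives $G\le(1-\varepsilon)(A+G)$, that is, $\varepsilon G\le(1-\varepsilon)A$. Finally,
\[
\min\{G,\;R_0-A\}\le\varepsilon G+(1-\varepsilon)(R_0-A)\le(1-\varepsilon)R_0 .
\]

\section{Proof of Proposition~\ref{prop:code}}
\label{app:code}

We use $N$ blocks of length $k$. The rates $R_1$ and $R_2$ are measured per block.

\emph{Code construction:} Draw $e^{NR_1}$ first level codewords $U^N$ with i.i.d.\ symbols. For each of them, draw $e^{NR_2}$ second level codewords $\bX^N$, symbol by symbol, from the law of $\bX$ given $U$. Assign the sequences $W^N$ independently and uniformly to $\lfloor e^{NkR_0}\rfloor$ bins.

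\emph{Relay processing:} The relay decodes the first level codeword, applies $f$ to each block, and sends the bin index of the resulting sequence.

\emph{Decoding at the destination:} The destination decodes the first level codeword from $\bY^N$. It then recovers $W^N$ from the bin index and $(U^N,\bY^N)$. Finally it decodes the second level codeword from $(\bY^N,W^N)$.

\emph{Probability of error:} Define each error event in terms of the transmitted $U^N$ and the sequence $W^N$ computed from it. Averaged over the construction, the tuples $(U,\bX,\bY,\bY_r,W)$ of the $N$ blocks are i.i.d. All the information quantities below are finite, so the law of large numbers applies to their densities.
\begin{enumerate}
\item A wrong first level codeword is independent of both outputs. Threshold decoding therefore succeeds at both terminals if $R_1<\min\{\I(U;\bY),\I(U;\bY_r)\}$.
\item For $\eta>0$, at most $e^{N(\H(W|U,\bY)+\eta)}$ sequences have conditional probability at least $e^{-N(\H(W|U,\bY)+\eta)}$ given $(U^N,\bY^N)$. With probability tending to one, $W^N$ is among them. For small $\eta$, it is also the only one of them in its bin with probability tending to one.
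\item A wrong second level codeword is independent of $(\bY^N,W^N)$ given $U^N$. Threshold decoding therefore succeeds if $R_2<\I(\bX;\bY,W|U)$.
\end{enumerate}
A level whose mutual information is zero is given a single codeword. The union bound proves \eqref{eq:code} in the discrete case.

In the Gaussian case, replace by zero any codeword whose power exceeds $P+\eta$. This affects the transmitted codeword with vanishing probability. Then let $\eta\to0$, using the fact that capacity is concave, and hence continuous, in the power.

\section{Proof of Theorem~\ref{thm:ssdf}}
\label{app:ssdf}

The block $\bX$ has law $p^k$, so $\I(\bX;\bY)=kC$. The rate claim follows from Proposition~\ref{prop:code} and \eqref{eq:ba}. It remains to bound $a$ and $b$.

\emph{An idealized relay.} Let
\[
B=1\{L_r>\ln M+\tau\},\qquad W^\circ=BJ .
\]
We have $W=W^\circ$ unless some word with index $j\ne J$ passes the test of the relay. Such a word is independent of $\bY_r$, and $\E\,e^{i(\bX_j;\bY_r)}=1$. By Markov's inequality it passes with probability at most $e^{-\tau}/M$. Hence $\Pr(W\ne W^\circ)\le e^{-\tau}\le1/2$. Both variables take $M+1$ values, so Fano's inequality gives
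\begin{equation}
\label{eq:fano}
\H(W|W^\circ)\le\varphi,\qquad \H(W^\circ|W)\le\varphi .
\end{equation}

\emph{The bound on $a$.} The law of $W$ given $(U,J)$ depends only on $(U,\bX)$. Thus
\[
a=\H(W|U,J)\le\H(W^\circ|J)+\varphi\le\H(B)+\varphi\le\ln2+\varphi .
\]

\emph{The bound on $b$.} Define
\[
\Lambda=\frac1M\sum_{j=1}^M e^{i(\bX_j;\bY)} .
\]
This is the density of the law of $(U,\bY)$ with respect to the product of its marginals. Let $\E_0$ denote expectation under the product law. Then
\begin{equation}
\label{eq:Lambda}
\E(\ln\Lambda)^-=\E_0\big[\Lambda\ln(1/\Lambda)\,1\{\Lambda<1\}\big]\le e^{-1},
\qquad \ln\Lambda\ge L-\ln M,
\qquad \I(U;\bY)=\E\ln\Lambda .
\end{equation}

By Bayes' rule, the posterior probability of the true index given $(U,\bY)$ is $\rho=e^L/(M\Lambda)$. Since $\rho\le1$,
\[
\ln(1/\rho)=(\ln M-L+\ln\Lambda)^+\ge(\ln M-L)^+-(\ln\Lambda)^- .
\]
For $j\ge1$, the event $W^\circ=j$ implies $J=j$. So when $B=1$, the posterior probability of the realized value of $W^\circ$ is at most $\rho$. Discarding the nonnegative contribution of $B=0$ to the entropy, we obtain
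\[
\H(W^\circ|U,\bY)\ge\E\big[B\ln(1/\rho)\big]\ge\E\big[B(\ln M-L)^+\big]-e^{-1}.
\]
By \eqref{eq:fano}, $b\ge\H(W^\circ|U,\bY)-\varphi$. This proves \eqref{eq:b}.

\section{Proof of Proposition~\ref{prop:LO}}
\label{app:LO}

We use the reverse hypercontractive inequality of \cite{MOS13} in the following form. Let $\mu=\mu_1\times\cdots\times\mu_n$ and $0<u<1$. Let $T(y^n,\cdot)$ be the kernel that keeps each $y_t$ with probability $1-u$ and otherwise resamples it from $\mu_t$, independently over $t$. Then for every set $\mathcal A$,
\begin{equation}
\label{eq:rh}
\int\ln T(y^n,\mathcal A)\,d\mu(y^n)\ge\frac1u\ln\mu(\mathcal A).
\end{equation}

Consider a code of length $n$ and rate $R$ in which the relay sends $F=g(Y_r^n)$. Put $a_n=\H(F|X^n)$ and $b_n=\H(F|Y^n)\le nR_0$. By Fano's inequality,
\[
nR\le\I(X^n;Y^n,F)+o(n)\le nC+b_n-a_n+o(n).
\]

Define the Markov kernel
\[
Q(y'|y)=\frac{(1-u)1\{y'=y\}+u\max_xw(y'|x)}{1+u(\alpha-1)} .
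\]
Given $X^n=x^n$, take $\mu_t=w(\cdot|x_t)$. Then $T\le(1+u(\alpha-1))^nQ^n$ entrywise. Moreover, $Y^n$ has law $\mu$ and is independent of $F$, and $\mu(g^{-1}(F))$ is the conditional probability of $F$. Using \eqref{eq:rh} with $\mathcal A=g^{-1}(F)$,
\[
b_n\le-\E\ln Q^n\big(g^{-1}(F)\,\big|\,Y^n\big)\le\frac{a_n}{u}+nu(\alpha-1).
\]
Hence
\[
b_n-a_n\le(1-u)b_n+nu^2(\alpha-1)\le n\big[R_0-uR_0+u^2(\alpha-1)\big].
\]
The choice $u=R_0/(2(\alpha-1))$ completes the proof.

\section{Proof of Lemma~\ref{lem:main}}
\label{app:lemma}

\emph{The limit law.} In the Gaussian case write $X=\sqrt P\,G_0$, where $G_0$ is standard normal. A direct computation gives
\[
\frac{i(X;Y)-C}{\sqrt{P/(1+P)}}=\frac{\sqrt P\,(G_0^2-Z^2)+2G_0Z}{2\sqrt{1+P}},
\]
and the same formula holds for $Y_r$ with $Z_r$ in place of $Z$. These two variables have mean zero, variance one and covariance $P/(2(1+P))$, which proves \eqref{eq:Vk}. Their third absolute moments are bounded uniformly in $P$.

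Let $k$ vary along the sequence so that $\sigma=\sqrt{kV}\to\infty$. Since $V$ is bounded, $k\to\infty$. Passing to subsequences, we may assume that $\kappa$ converges, and we have $0\le\kappa\le1/4$. By Lyapunov's central limit theorem,
\[
\Big(\frac{L-kC}{\sigma},\frac{L_r-kC}{\sigma}\Big)\to(G,G_r)
\]
in distribution, where $G$ and $G_r$ are jointly Gaussian and standard, with correlation $\kappa_\infty=\lim\kappa$. The same holds for a fixed discrete channel, with $\kappa_\infty=0$.

\emph{The values of $a$ and $b$.} Take $\tau=3\ln\sigma$. The ratio $C/V$ is bounded: it is constant for a fixed discrete channel, and it is at most $\ln2$ for $P\le1$. Also $0\le\ln M-kC\le\ln2$. Therefore $\ln M=O(\sigma^2)$ and $\varphi\to0$. By \eqref{eq:a},
\[
a\le\ln2+o(1).
\]
Next, $\tau/\sigma\to0$, and the function $(x,y)\mapsto x^-\,1\{y>0\}$ is nonnegative and lower semicontinuous. So \eqref{eq:b} and the portmanteau theorem give
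\[
\liminf\frac b\sigma\ge\E\big[G^-\,1\{G_r>0\}\big]=\frac{1-\kappa_\infty}{\sqrt{8\pi}} .
\]
With $\theta=(1-\kappa)^2V/(8\pi)$, this reads $b\ge(1-o(1))\sqrt{k\theta}$.

\emph{The choice of $k$.} Fix $\eta\in(0,1)$ and let
\[
k=\big\lfloor(1-\eta)^2\theta/R_0^2\big\rfloor .
\]
Since $R_0/V\to0$, we have $k\to\infty$ and $\sigma\to\infty$. Eventually $b\ge(1-\eta)\sqrt{k\theta}$, and then
\[
\frac bk\ge(1-\eta)\sqrt{\theta/k}\ge R_0 .
\]
So \eqref{eq:ts} applies and gives
\[
\Gamma(R_0)\le\frac{(\ln2+o(1))\,R_0}{(1-\eta)\sqrt{k\theta}}
=\frac{(\ln2+o(1))\,R_0^2}{(1-\eta)^2\,\theta}.
\]
Letting $\eta\to0$ proves the lemma.

\section{Proof of Theorem~\ref{thm:gauss}}
\label{app:gauss}

\emph{Upper bound on $\Gamma$.} For $P\le1$ we have $(1-\kappa)^2\ge9/16$. Lemma~\ref{lem:main} then gives $\Gamma\le31R_0^2/V$ eventually, along any sequence with $R_0/V\to0$.

For $P>1$, use SSDF with power one. Add to the transmitted block an independent block $\bX_0$ with i.i.d.\ $\mathcal N(0,P-1)$ symbols, and include $\bX_0$ in $U$. The relay subtracts $\bX_0$ before applying its test. The total input is i.i.d.\ $\mathcal N(0,P)$, so the first term of \eqref{eq:ba} is $kC$. The quantities $a$ and $b$ are those for power one. Hence \eqref{eq:ts} yields the bound of Lemma~\ref{lem:main} for power one, namely
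\[
\Gamma\le\Big(\frac{32}{9}\cdot8\pi\ln2+o(1)\Big)R_0^2 .
\]
The constant is less than $62$, and $V<1$.

These bounds hold along every sequence with $R_0/V\to0$. So there is a universal $\eta_0>0$ such that $\Gamma\le62R_0^2/V$ whenever $R_0\le\eta_0V$. In that range $1/V\le(1+\eta_0)/(V+R_0)$. If instead $R_0>\eta_0V$, then
\[
\Gamma\le R_0\le\Big(1+\frac1{\eta_0}\Big)\frac{R_0^2}{V+R_0}.
\]
The two cases together give the right side of \eqref{eq:gauss}.

\emph{Lower bound on $\Gamma$.} Since $R_0=\frac12\ln(1+S)$, Proposition~\ref{prop:EGN} is equivalent to
\[
\Gamma\ge\frac12\ln\Big(1+\frac{S^2}{S+V+SV}\Big).
\]
As $R_0/V\to0$, the right side is $(2-o(1))R_0^2/V$.

Put $z=R_0^2/(V+R_0)$. If $R_0\le1/2$, then $z\le1/2$. Using $V<1$ and $S\ge2R_0$,
\[
\frac{S^2}{S+V+SV}\ge\frac{S^2}{2S+V}\ge\frac{4R_0^2}{4R_0+V}\ge z .
\]
Hence $\Gamma\ge\frac12\ln(1+z)\ge z/3$. If $R_0>1/2$, then Proposition~\ref{prop:EGN} gives $C(R_0)-C\le\frac12\ln2<R_0\ln2$. Hence $\Gamma\ge(1-\ln2)R_0\ge0.3z$.

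\section{Proof of Theorem~\ref{thm:energy}}
\label{app:energy}

Write $P_r=\gamma P$, so that $S=h\gamma P$.

\emph{Lower bound on $\cE_b$.} Put $u=h\gamma/(1+h\gamma)$. Proposition~\ref{prop:EGN}, together with $\ln(1+x)\le x$ and $V\le P$, gives $C_P(R_0)\le\frac P2(1+u)$. Hence
\[
\frac{\cE_b}{2\ln2}\ge\inf_{\gamma\ge0}\frac{1+\gamma}{1+u}\ge1-\sup_{\gamma\ge0}\,(u-\gamma)^+ .
\]
If $h\le1$, then $u\le\gamma$, so direct transmission is optimal. If $h>1$, the supremum is attained at $1+h\gamma=\sqrt h$. It equals $(1-1/\sqrt h)^2$, which is at most $(1-1/h)^2$.

\emph{Upper bound on $\cE_b$.} Let $h>1$. Theorem~\ref{thm:gauss} gives $C_P(R_0)\ge C+R_0-KR_0^2/V$. Letting $P\to0$ with $\gamma$ fixed,
\[
\liminf_{P\to0}\frac{2C_P(R_0)}{P}\ge1+h\gamma-\frac K2h^2\gamma^2 .
\]
Choose $\gamma=(h-1)/(Kh^2)$, which is at most $1/4$. The right side becomes $1+\gamma+d$, where $d=(1-1/h)^2/(2K)\le1/2$. Therefore
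\[
1-\frac{\cE_b}{2\ln2}\ge1-\frac{1+\gamma}{1+\gamma+d}=\frac d{1+\gamma+d}\ge\frac d2 ,
\]
which is the claimed bound.

\end{document}
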